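\documentclass[11pt, a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\sG}{\mathsf G}
\DeclareMathOperator{\tr}{tr}

\title{Triangulations of non-orientable surfaces:\\
exact recurrence, uniform asymptotics and Stokes constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\sP(n,v)$ be the number of rooted triangulations, with $2n$ faces and $v$ vertices, of the non-orientable surface with $h=n+2-v$ cross-caps. Grafting a leaf on the dual map turns a Pfaffian identity into a Riccati equation for these numbers. We read this equation as a backward chain with summable defects and prove that, as $h\to\infty$ and uniformly in $v\ge1$,
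\[
\sP(n,v)\sim\frac{\Gamma(h-1)\,H(\alpha)}{4\pi^{3/2}\,\sigma\,\Gamma^*(v)\,\Gamma^*(\frac v{2\alpha})\,a(\alpha)^{h-1}\,\xi(\alpha)^{n+1}},
\qquad\text{where}\quad\frac{\alpha}{a(\alpha)}=\frac v{h-1}.
\]
Here $a,\xi,H,\sigma$ are elementary and $\Gamma^*$ is the ratio of $\Gamma$ to Stirling's approximation. The same argument proves the conjecture of Garoufalidis and Mari\~no that the Stokes constant of non-orientable maps is $i\sqrt6$. We also deduce that uniform non-orientable triangulations with $h$ proportional to $n$ converge locally to the planar stochastic hyperbolic triangulations.
\end{abstract}

\section{Introduction}

\paragraph{Maps of large genus.}
On a fixed surface, rooted maps were counted asymptotically by Bender and Canfield~\cite{BC}, and triangulations by Gao~\cite{Gao}. The answers involve two universal sequences, $t_g$ for orientable surfaces and $p_g$ for non-orientable ones. The first is governed by the Painlev\'e~I equation, which gives its exact growth~\cite{GLM}. Following work in physics~\cite{BN,HM}, Garoufalidis and Mari\~no~\cite{GM} made two conjectures on the second. One says that $p_g$ is governed by a Riccati equation coupled to Painlev\'e~I, and was proved by Carrell~\cite{Car}. The other says that the Stokes constant of this equation is $i\sqrt6$. We know of no earlier proof of it.

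When the genus grows with the size, the known results mostly concern orientable surfaces. Budzinski and Louf~\cite{BL} used the Goulden--Jackson recurrence~\cite{GJ} to count triangulations of linear genus up to a factor $e^{o(n)}$, and to prove the Benjamini--Curien conjecture on their local limit; see also~\cite{Lions}. Equivalents that are uniform in two parameters have been obtained for one-face maps, by a random walk method~\cite{EFLW}, and for Weil--Petersson volumes~\cite{WP}. On non-orientable surfaces, Bernardi and Chapuy~\cite{BCh} counted one-face cubic maps, which is our case $v=1$, and Bonzom, Chapuy and Do\l\k{e}ga~\cite{BCD} derived exact recurrences from the BKP hierarchy. To our knowledge these recurrences have not given asymptotics in linear genus, even on the exponential scale.

\paragraph{The question.}
We ask how many triangulations with $2n$ faces a non-orientable surface has when its number $h$ of cross-caps tends to infinity, at any speed up to the maximum $h=n+1$. We also ask what a uniform one looks like near its root.

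\paragraph{Main results.}
We first obtain a Riccati equation for the generating series of $\sP(n,v)$, with coefficients that count orientable triangulations (Theorem~\ref{thm:riccati}). It has three consequences.
\begin{enumerate}
\item \emph{Uniform asymptotics} (Theorem~\ref{thm:uniform}). The equivalent in the abstract holds as $h\to\infty$, with no restriction on $v$. Together with Gao's theorem for fixed $h$, it covers every way in which $n$ can tend to infinity.
\item \emph{The Stokes constant} (Theorem~\ref{thm:stokes}). Conjecture~2 of~\cite{GM} is true. This determines the asymptotics of $p_g$.
\item \emph{Local limit} (Theorem~\ref{thm:local}). If $h/n$ has a limit in $]0,1[$, the uniform non-orientable triangulation converges locally to a planar stochastic hyperbolic triangulation with an explicit parameter.
\end{enumerate}

\paragraph{Methods.}
The strategy comes from Bodini's study of depths in linear $\lambda$-terms~\cite{Bod}, which are rooted orientable cubic maps in disguise. There, a grafting identity trades a marked leaf for a derivative in the size, and the product terms of the resulting recurrence are rare. The linear part is unrolled along a backward chain and compared with an explicit solution whose defect is summable.

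We follow this plan with a chain that removes one cross-cap at each step. To keep track of the surface, we combine grafting with the band structure of a skew form in a basis of orthogonal polynomials, a device used in~\cite{BN,AvM}. The chain gives the asymptotics up to one unknown constant. For Weil--Petersson volumes, Liu and Xu~\cite{LX} determine such a constant from Painlev\'e~I. Here the corresponding Stokes constant is itself unknown, so we work from the opposite end: we evaluate the constant near the maximal genus, from the number of closed linear $\lambda$-terms~\cite{BGJ}.

\paragraph{Organisation.}
The Riccati equation is derived in Section~\ref{sec:exact}. Section~\ref{sec:bulk} treats the range $v/\log h\to\infty$. Section~\ref{sec:window} treats $v=O(\log h)$ and joins the two ranges. Sections~\ref{sec:stokes} and~\ref{sec:local} contain the two applications, and Section~\ref{sec:conclusion} lists open questions.

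\section{The model and an exact recurrence}
\label{sec:exact}

\begin{definition}
A \emph{triangulation} is a connected closed surface made of $2n$ triangles glued along their sides, up to isomorphism. Loops and multiple edges are allowed. It is \emph{rooted} by marking one of its $12n$ flags. If it has $v$ vertices, its \emph{Euler genus} is $h=n+2-v$. We write $\sP(n,v)$ and $\tau(n,v)$ for the numbers of non-orientable and of orientable rooted triangulations.
\end{definition}

For $n\ge1$ let $P_n(N)=\sum_v\sP(n,v)N^v$ and $\tau_n(N)=\sum_v\tau(n,v)N^v$, and put $P_0=N$, $\tau_0=N^2$. With $\theta=z\partial_z$, define
\[
P=\sum_{n\ge0}P_nz^n,\qquad \tau=\sum_{n\ge0}\tau_nz^n,\qquad R=N+z(6\theta+4)\tau,\qquad B(N)=\tau(N)-\tau(N-1).
\]

\begin{theorem}
\label{thm:riccati}
We have
\begin{gather}
P=R+2z(6\theta+4)P+zP^2+2zBP,\label{eq:riccati}\\
P(N)\,\bigl[N+1-zR(N+1)P(N+2)\bigr]=R(N)\,R(N+1).\label{eq:shift}
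\end{gather}
\end{theorem}

From $\tau_1=4N^3+N$ and $\tau_2=32N^4+28N^2$ one gets
\[
P_1=9N^2+6N,\quad P_2=118N^3+174N^2+128N,\quad P_3=1773N^4+4236N^3+6786N^2+3780N .
\]

\paragraph{Matrix integrals.}
Let $V(\mu)=\mu^2/2-t\mu^3/3-s\mu$ and $\langle f\rangle=\int fe^{-V}d\mu$, expanded as a formal series in $t$ and $s$. Let
\[
Z_k=\frac1{k!}\int\prod_{i<l\le k}(\mu_i-\mu_l)^2\prod_ie^{-V(\mu_i)}d\mu_i,\qquad
Y_k=\frac1{(k/2)!}\int\prod_{i<l\le k/2}(\mu_i-\mu_l)^4\prod_ie^{-V(\mu_i)}d\mu_i,
\]
the latter for even $k$. Consider connected maps $\mathfrak m$, on arbitrary closed surfaces, with $n_3$ vertices of degree $3$ and $n_1$ leaves. Give them the weight $\mathrm{wt}=t^{n_3}s^{n_1}/|\mathrm{Aut}\,\mathfrak m|$, where automorphisms may reverse orientation. If $f$ is the number of faces and $\chi$ the Euler characteristic, the Wick expansions of the unitary and symplectic ensembles~\cite{BIZ,MW} read, up to additive constants,
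\begin{equation}\label{eq:wick}
\log Z_k=2\sum_{\mathfrak m\text{ orientable}}k^f\,\mathrm{wt},\qquad \log Y_k=\sum_{\mathfrak m}(-1)^\chi k^f\,\mathrm{wt}.
\end{equation}
So $F_k=\log Y_k-\frac12\log Z_k$ is the sum over non-orientable maps. Maps without leaves are dual to triangulations, with $f=v$ and $\chi=v-n$.

\begin{lemma}[Grafting]
\label{lem:graft}
With $\mathcal E=3t\partial_t+s\partial_s$,
\[
\partial_s\log Z_k=ks+k^2t+t\,\mathcal E\log Z_k,\qquad \partial_sF_k=-\tfrac12kt+t\,\mathcal EF_k .
\]
\end{lemma}

\begin{proof}
This is the bijection of~\cite{Bod}, drawn on a surface. Delete a marked leaf and smooth its neighbour. The result is a map on the same surface, with the same number of faces and with one of its $3n_3+n_1$ edge-sides marked. Grafting a leaf on that side is the inverse operation. The construction fails for the single edge and for a loop with a pendant leaf, on the sphere or on the projective plane. These three maps give the explicit terms.
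\end{proof}

\paragraph{Proof of Theorem~\ref{thm:riccati}.}
Let $\pi_l$ be the monic orthogonal polynomials for $\langle\cdot\rangle$, with $\nu_l=\langle\pi_l^2\rangle$, $\gamma_l=\nu_l/\nu_{l-1}$ and $\mu\pi_l=\pi_{l+1}+\beta_l\pi_l+\gamma_l\pi_{l-1}$. Then $Z_k=\nu_0\cdots\nu_{k-1}$. Differentiation in $s$ and integration by parts give the classical relations~\cite{BIZ}
\begin{equation}\label{eq:toda}
\begin{aligned}
\partial_s\log\nu_l&=\beta_l,&\qquad \partial_s\beta_l&=\gamma_{l+1}-\gamma_l,\\
l&=\gamma_l\bigl(1-t(\beta_l+\beta_{l-1})\bigr),& s&=\beta_l-t(\beta_l^2+\gamma_l+\gamma_{l+1}).
\end{aligned}
\end{equation}
Let $[f,g]=\langle fg'-f'g\rangle$. By de Bruijn's formula~\cite{dB}, $Y_k$ is the Pfaffian of $([\pi_i,\pi_l])_{0\le i,l<k}$, and any monic basis gives the same value. For $i<l$ we have $[\pi_i,\pi_l]=\langle\pi_i\pi_l'\rangle=\langle V'\pi_i\pi_l\rangle$. This is $l\nu_{l-1}$ if $l=i+1$, is $-t\nu_l$ if $l=i+2$, and vanishes otherwise. Expanding along the last column gives, for even $k\ge4$,
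\begin{equation}\label{eq:pf}
Y_k=(k-1)\nu_{k-2}Y_{k-2}-t^2\nu_{k-1}\nu_{k-2}Y_{k-4}.
\end{equation}
For fixed $f,g$ we have $\partial_s[f,g]=\frac12[\mu f,g]+\frac12[f,\mu g]$. So $2\partial_sY_k$ is the sum over $i<k$ of the Pfaffians in which $\pi_i$ is replaced by $\mu\pi_i$, that is, $2\partial_sY_k=(\beta_0+\dots+\beta_{k-1})Y_k-t\nu_kY_{k-2}$. Hence
\[
y_k:=\partial_sF_k=-\frac{t\,\nu_kY_{k-2}}{2Y_k}.
\]
Inserting this in~\eqref{eq:pf}, and taking its logarithmic derivative, we find
\begin{gather}
y_k\,(k-1+2t\gamma_{k-1}y_{k-2})=-\tfrac12t\gamma_k\gamma_{k-1},\label{eq:yshift}\\
\partial_sy_k=y_k\bigl(\beta_k-\tfrac12(\beta_{k-1}+\beta_{k-2})+y_{k-2}-y_k\bigr).\notag
\end{gather}
Eliminating $y_ky_{k-2}$, with the third relation of~\eqref{eq:toda} at $l=k-1$, leaves
\begin{equation}\label{eq:yric}
\partial_sy_k=\bigl(\beta_k-\tfrac1{2t}\bigr)y_k-y_k^2-\tfrac14\gamma_k .
\end{equation}

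Now put $N=-k$ and $z=-t^2$. The series $\tau$ is invariant under $(z,N)\mapsto(-z,-N)$, because $h$ is even on orientable surfaces. We have $\gamma_k=\partial_s^2\log Z_k$ and $\beta_k=\partial_s\log(Z_{k+1}/Z_k)$. So~\eqref{eq:wick} and Lemma~\ref{lem:graft} give, at $s=0$,
\begin{align*}
y_k&=\tfrac t2P,&\beta_k&=-tB,&\gamma_k&=-R,\\
\partial_sy_k&=\tfrac{t^2}2(6\theta+4)P,&\partial_s\beta_k&=1-t^2(6\theta+4)B,&\partial_s\gamma_k&=-t(6\theta+2)R .
\end{align*}
Then~\eqref{eq:yric} is~\eqref{eq:riccati} and~\eqref{eq:yshift} is~\eqref{eq:shift}. Their coefficients are polynomials in $N$ and agree for infinitely many $N$, hence for all $N$. \hfill$\square$

\medskip
Let $\sG_k=z(6\theta-2k)$, so that $\sG_{k+l}(fg)=(\sG_kf)g+f\,\sG_lg$. Put
\[
x=Nz,\qquad r=zR,\qquad q=1-2zB,\qquad w=q-2zP,
\]
and write $q'=\sG_1q$, $w'=\sG_1w$, $r'=\sG_2r$, $r''=\sG_3r'$, $r'''=\sG_4r''$.

\begin{corollary}
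We have
\begin{gather}
qr=x+r',\qquad q^2+2q'=1-8r,\label{eq:qr}\\
w^2-4w'=1-12r-6q',\label{eq:w}\\
x^2-r'^2+2rr''=r^2(1-8r),\label{eq:p34}\\
[z^m]\,r=\frac{m-4/3}{m-1}\,[z^m]\bigl(6r^2+36z^2\theta(\theta-\tfrac23)r\bigr)\qquad(m\ge2).\label{eq:GJ}
\end{gather}
\end{corollary}

\begin{proof}
By~\eqref{eq:toda}, $\partial_s\gamma_k=2\gamma_k\beta_k-(\gamma_k-k)/t$ and $\partial_s\beta_k=(\beta_k-s)/t-\beta_k^2-2\gamma_k$. The substitutions above turn these into~\eqref{eq:qr}. With $p=zP$, equation~\eqref{eq:riccati} is $qp=r+p^2+2\sG_1p$, which gives~\eqref{eq:w}. Since $\sG_3x=0$, we have $q'r+qr'=r''$, and eliminating $q$ gives~\eqref{eq:p34}. Applying $\sG_6$, with $\sG_21=-4z$, yields $r'-2zr=r'''+12rr'$, which is~\eqref{eq:GJ}.
\end{proof}

Equation~\eqref{eq:GJ} is the Goulden--Jackson recurrence~\cite{GJ}.

\section{Asymptotics in the bulk}
\label{sec:bulk}

We index triangulations by $j=h-1$ and $m=n+1$, so that $v=m-j$. For $\alpha>0$ let
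\begin{equation}\label{eq:param}
\xi=\frac{\cosh\alpha}{4(\cosh^2\alpha+2)^{3/2}},\qquad
a=\frac{\sinh2\alpha}6+\frac23\tanh\alpha-\alpha,\qquad
H=\frac{e^{-\alpha}\sinh\alpha}{\sqrt{\cosh^2\alpha+2}} .
\end{equation}
The derivative $\dot a=\frac23\sinh^2\alpha\tanh^2\alpha$ increases from $0$ to $\infty$. So $\alpha/a=v/j$ has a unique solution $\alpha_*$. A star will denote values at $\alpha_*$. Set
\[
\sigma^2=m\Bigl(\frac vj-\frac1{\dot a_*}\Bigr)>0,\qquad
\Omega(j,m)=\frac{\Gamma(j)\,H_*}{\sqrt{2\pi}\,\sigma\,a_*^{\,j}\,\xi_*^{\,m}} .
\]

\begin{theorem}
\label{thm:bulk}
There is a constant $K$ such that $\sP(n,v)=(K+o(1))\,\Omega(j,m)$ whenever $j\to\infty$ and $v/\log j\to\infty$.
\end{theorem}

\paragraph{Notation.}
Since $z^mN^v=N^{-j}x^m$, we may write $r=\sum_{j\ge0}N^{-j}r_j(x)$, and likewise for $q$ and $w$. The terms of index $j$ are divisible by $x^j$, and $r_j=0$ for odd $j$. In these variables $\theta=x\partial_x$ and $\sG_1=G/N$ with $G=x(6\theta-2)$. Moreover
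\begin{equation}\label{eq:extract}
\sP(n,v)=\tfrac12[x^m](q_j-w_j).
\end{equation}
At order $0$ we get $r_0=x(1-8r_0)^{-1/2}$, $q_0=\sqrt{1-8r_0}$ and $w_0=\Delta:=\sqrt{1-12r_0}$. Put
\[
x_c=\frac1{12\sqrt3},\qquad X=\frac x{x_c},\qquad\omega=\frac1\Delta=\sum_k\omega_kx^k,\qquad U=\frac2{\sqrt{q_0}\,(q_0+\Delta)} .
\]
A function is \emph{regular} if it is holomorphic at every point of $\{|x|\le x_c\}\setminus\{x_c\}$ and is a meromorphic function of $(1-X)^{1/4}$ near $x_c$. We write $f\preceq g$ if $|[x^m]f|\le[x^m]g$ for all $m$, and $f^\sharp=\sum_m|[x^m]f|\,x^m$. The letters $c,C$ denote positive constants that may change from line to line.

\begin{lemma}
\label{lem:planar}
(1) The series $\omega$ and $U$ have nonnegative coefficients, and $1/q_0\preceq\omega$. The series $1/q_0$ and $U^{\pm1}$ converge absolutely at $x_c$. All these series, and all $r_j,q_j,w_j$, are regular.

(2) Define $\alpha(x)$ by $e^{-\alpha}=x^{1/2}U$. Then $\xi(\alpha)=x$, $H=x^{1/2}U\Delta$, $a=\Delta/(12x)-\alpha$, and
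\[
\theta\alpha=-\tfrac12q_0\omega^3,\qquad\theta a=-\frac\Delta{12x}=-(a+\alpha),\qquad Gq_0=-2xq_0\omega^2 .
\]
As $x\to0$, $\alpha=\frac12\log\frac1x+O(x)$ and $\Delta=1-6x+O(x^2)$. Near $x_c$, each of $\alpha,\Delta,a^{1/5}$ is a holomorphic function of $(1-X)^{1/4}$ with a simple zero.

(3) For some $\eta>0$, the inverse function $x(a)$ is holomorphic on the sector $\Sigma=\{a\ne0:|\arg a|\le\frac\pi2+2\eta\}$. It satisfies $0<|x|<x_c$, and it tends to $x_c$ at $0$ and to $0$ at infinity.
\end{lemma}

\begin{proof}
(1) By~\cite[Theorem VI.6]{FS}, $r_0$ has radius of convergence $x_c$, with $r_0(x_c)=\frac1{12}$, and its only singularity on the circle is a square root at $x_c$. Its coefficients are nonnegative, hence so are those of $1-(q_0+\Delta)/2$, whose value at $x_c$ is less than $1$. The claims on $\omega$, $U$ and $q_0$ follow. From $x=q_0(1-q_0^2)/8$ and $2\Delta^2=3q_0^2-1$ we get
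\[
\theta q_0=-4x\omega^2,\qquad\theta\Delta=-6xq_0\omega^3,\qquad q_0-3\theta q_0=q_0\omega^2 .
\]
At order $j\ge1$, \eqref{eq:qr} is a linear system for $(r_j,q_j)$ with determinant $2\Delta^2$, and~\eqref{eq:w} gives $2\Delta w_j$. So $r_j,q_j,w_j$ are polynomials in $q_0,\Delta,\omega$.

(2) As $q_0^2-\Delta^2=4r_0=4x/q_0$, we have $\tanh\alpha=\Delta/q_0$ and $\cosh^{-2}\alpha=4x/q_0^3$. Hence $q_0^2=\cosh^2\alpha/(\cosh^2\alpha+2)$, which gives the expressions for $\xi$, $H$ and $a$. The derivatives follow from the last display. Near $x_c$, use $a\sim\frac2{15}\alpha^5$.

(3) Let $u=1/x$. On the half-plane $\Re u>1/x_c$ the derivative $da/du=\Delta/12$ has positive real part, so $a$ is injective there. The function $r_0$ is injective and real on the real axis, so $\Im r_0$ has the sign of $\Im x$. Thus $\Im\Delta$ has the sign of $\Im u$, and $\Re a<0$ on the boundary line except at $u=1/x_c$. Since $a\to\infty$ with $u$, the image of the half-plane contains $\{\Re a\ge0\}\setminus\{0\}$. Near $0$ it contains the directions $|\arg a|\le\frac{9\pi}{16}$, because $a\sim c(u-1/x_c)^{5/4}$. Near infinity, $12a=u-6\log u+O(1)$ can be inverted for $|\arg a|\le\frac{3\pi}4$. Compactness gives $\eta$.
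\end{proof}

\paragraph{The backward chain.}
Define
\[
Df=12x\omega\,\theta f,\qquad Tf=12x(\theta-\tfrac12)(\omega f),\qquad M_1=\frac x{1-X},\qquad M_{j+1}=TM_j .
\]
By Lemma~\ref{lem:planar}, $D=-d/da$. In coefficients,
\[
[x^m]Tf=12(m-\tfrac32)\sum_{k\ge0}\omega_k\,[x^{m-1-k}]f .
\]
Thus $T$ describes a chain that moves from $(j,m)$ to $(j-1,m-1-k)$ with weight $12(m-\frac32)\omega_k$. A step removes one cross-cap and $k$ vertices, and $[x^m]M_j$ is a positive harmonic function for these weights.

Let $\|f\|_j$ be the least $C$ such that $f\preceq CM_j$. Then $\|Tf\|_{j+1}\le\|f\|_j$. The series $M_j$ is regular, has exact order $\Delta a^{-j}$ at $x_c$, and has positive coefficients from $x^j$ on. By singularity analysis~\cite{FS}, $\|f\|_j$ is therefore finite for every regular $f$ that is divisible by $x^j$ and is $O(\Delta a^{-j})$ at $x_c$.

The next lemma says that product terms are rare.

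\begin{lemma}
\label{lem:rare}
(1) If $b$ converges absolutely at $x_c$, then $bf\preceq b^\sharp(x_c)f$ for $f=M_j$ and for $f=\omega M_j$.

(2) $DM_j\preceq(1+\frac1j)M_{j+1}$ and $\omega M_1M_j\preceq\frac1{6j}M_{j+1}$.

(3) $\omega M_iM_{j-i}\preceq Cj^{-2}2^{-i}M_j$ for $2\le i\le j/2$.
\end{lemma}

\begin{proof}
For $j\ge1$ let $\mathcal C_j$ be the cone of series $f=\sum_vf_vX^v$ with $f_v\ge0$ and $(v+1)f_{v+1}\ge(v+j)f_v$. The ratio $(v+j)/(v+1)$ is nonincreasing in $v$. So $\mathcal C_j$ is stable under multiplication by $X$, and hence by $\omega$. The operator $\theta+j-\frac12$ maps $\mathcal C_j$ into $\mathcal C_{j+1}$. Write $M_j=x^jL_j$. Then $L_{j+1}=12(\theta+j-\frac12)(\omega L_j)$, so $L_j$ and $\omega L_j$ belong to $\mathcal C_j$ by induction. In particular their coefficients in $X$ are nondecreasing, which proves~(1).

The first bound in (2) holds because $\omega\,\theta M_j\preceq\theta(\omega M_j)$ and all exponents are at least $j$. If $f\in\mathcal C_j$, then $jf\preceq(1-X)\partial_Xf$, whence $jf/(1-X)\preceq(\theta+j)f$. For $f=\omega L_j$ this gives $6j\,\omega L_j/(1-X)\preceq L_{j+1}$, which is the second bound.

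Singularity analysis gives $\omega M_2\preceq C(\omega M_1)^2$, as both sides have order $(1-X)^{-5/2}$. Two applications of (2) then prove (3) for $i=2$. For $i\ge3$, note that $T(fg)=(Df)g+f\,Tg$ and $\omega M_i\preceq D^{i-1}(\omega M_1)$. Keeping one term in the Leibniz formula,
\[
\binom{j-2}{i-1}\,\omega M_iM_{j-i}\preceq T^{j-2}(\omega M_1\cdot M_1)\preceq M_j .
\]
Finally $\binom{j-2}{i-1}\ge\frac{(j-2)(j-3)}{(i-1)(i-2)}\binom{2i-4}{i-3}\ge c\,j^22^i$.
\end{proof}

\begin{lemma}
\label{lem:seq}
Let $(\rho_j)_{j\ge2}$ be nonnegative real numbers such that, for large $j$,
\[
\rho_j\le\max(\rho_{j-1},\rho_{j-2})+\frac C{j^2}\Bigl(1+\sum_{2\le i\le j/2}2^{-i}\rho_i\rho_{j-i}\Bigr).
\]
Then $(\rho_j)$ is bounded.
\end{lemma}

\begin{proof}
Comparison with a Catalan recurrence gives $\rho_j=O(\lambda^j)$ for some $\lambda\ge1$. Let $\lambda'=\max(1,2\lambda/3)$ and $\bar\rho_j=1+\max_{k\le j}\rho_k/\lambda'^k$. The series $\sum_i2^{-i}\rho_i/\lambda'^i$ converges, so $\bar\rho_j\le(1+Cj^{-2})\bar\rho_{j-1}$. Hence $\rho_j=O(\lambda'^j)$. After finitely many repetitions, $\lambda=1$.
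\end{proof}

\begin{proposition}[Summable defects]
\label{prop:defect}
We have $\|\omega r_j\|_j+\|\omega q_j^\sharp\|_j\le C(2/3)^j$ for $j\ge1$. There are regular series $e_i$ with $\|e_i\|_i\le Ci^{-2}$ such that
\begin{equation}\label{eq:unroll}
w_j=U\sum_{i=2}^jT^{j-i}e_i\qquad(j\ge2).
\end{equation}
\end{proposition}

\begin{proof}
The $r_j$ have nonnegative coefficients. For $j\ge2$, \eqref{eq:GJ} gives $r_j\preceq12r_0r_j+S_j$, where $S_j=36x^2\theta^2r_{j-2}+6\sum_{i=2}^{j-2}r_ir_{j-i}$. Iterating, $r_j\preceq\omega^2S_j$. This shows that $\|\omega r_2\|_2<\infty$, and that for $j\ge4$
\[
\omega r_j\preceq\tfrac14D^2(\omega r_{j-2})+6\omega\sum_{i=2}^{j-2}(\omega r_i)(\omega r_{j-i}).
\]
By Lemma~\ref{lem:rare}, the sequence $(7/4)^j\|\omega r_j\|_j$ satisfies the hypothesis of Lemma~\ref{lem:seq}, so it is bounded.

The second equation of~\eqref{eq:qr} reads $-q_0q_j=Gq_{j-1}+4r_j+\frac12\sum_{i=1}^{j-1}q_iq_{j-i}$. Thus $q_1=2x\omega^2$ and $\|\omega q_1^\sharp\|_1<\infty$. For $j\ge2$, using $1/q_0\preceq\omega$,
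\[
\omega q_j^\sharp\preceq\tfrac12D(\omega q_{j-1}^\sharp)+\frac{4\omega r_j}{q_0}+\omega\sum_{i=1}^{j-1}(\omega q_i^\sharp)(\omega q_{j-i}^\sharp).
\]
By Lemma~\ref{lem:rare}(2), the first term and the terms $i=1$, $i=j-1$ have total norm at most $(\frac12+\frac Cj)\|\omega q_{j-1}^\sharp\|_{j-1}$. So Lemma~\ref{lem:seq} applies to $(3/2)^j\|\omega q_j^\sharp\|_j$.

Equation~\eqref{eq:w} gives $w_1=\omega(2G\Delta-3Gq_0)=O(\Delta a^{-1})$, then $w_2=O(\Delta a^{-2})$, and for $j\ge3$
\[
w_j=\omega(2G-w_1)w_{j-1}+Ue_j,\qquad e_j:=-\frac\omega{2U}\Bigl(12r_j+6Gq_{j-1}+\sum_{i=2}^{j-2}w_iw_{j-i}\Bigr).
\]
By Lemma~\ref{lem:planar}(2), $\omega(2G-w_1)f=12x\bigl[\theta(\omega f)+(\theta\alpha)\,\omega f\bigr]$. Since $\theta\alpha=-\frac12-\theta U/U$, this equals $U\,T(f/U)$. So $\phi_j=w_j/U$ satisfies $\phi_j=T\phi_{j-1}+e_j$, which is~\eqref{eq:unroll} with $e_2=\phi_2$. Lemma~\ref{lem:rare} and the bounds on $r_j,q_j$ give
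\[
\|e_j\|_j\le\frac C{j^2}\Bigl(1+\sum_{2\le i\le j/2}2^{-i}\|\phi_i\|_i\,\|\phi_{j-i}\|_{j-i}\Bigr).
\]
By Lemma~\ref{lem:seq}, $\|\phi_j\|_j$ is bounded, and therefore $\|e_j\|_j\le Cj^{-2}$.
\end{proof}

\paragraph{Propagation of one defect.}
It remains to follow each $e_i$ along the chain.

\begin{proposition}
\label{prop:transfer}
Fix $i\ge1$. Let $e$ be regular, with $e(0)=0$ and $Ue=(\kappa\,\Gamma(i)+o(1))\,\Delta a^{-i}$ at $x_c$. If $j\to\infty$ and $v/\log j\to\infty$, then
\[
[x^m]\,UT^{j-i}e=(\kappa+o(1))\,\Omega(j,m).
\]
\end{proposition}

\begin{proof}
Put $k=j-i$ and $f=x^{-1/2}\omega e$. Then $UT^ke=H\,D^kf$, and $f=(\kappa\Gamma(i)+o(1))a^{-i}$ at $x_c$. We apply Cauchy's formula on the circle $x=\xi_*e^{\mathrm i\varphi}$.

Let $\delta=1-\xi_*/x_c$. By Lemma~\ref{lem:planar}(2), $\delta\asymp a_*/(a_*+\alpha_*)=j/m$. The quantity $1-a/(\alpha\dot a)$ is bounded below on $]0,\infty[$. Hence
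\[
\sigma^2\asymp v/\delta,\qquad\sigma^2\delta^2\asymp\min(v,j)\to\infty .
\]
Also $a_*\le j\alpha_*$ forces $\alpha_*=O(\log j)$, so $j/a_*=v/\alpha_*\to\infty$.

\emph{High derivatives.} We claim that
\begin{equation}\label{eq:high}
D^kf=(\kappa+o(1))\,\Gamma(j)\,a^{-j}\qquad\text{if }|\arg a|\le\eta,\quad j\to\infty,\quad j/|a|\to\infty .
\end{equation}
The term $\kappa\Gamma(i)a^{-i}$ contributes exactly $\kappa\Gamma(j)a^{-j}$. By Lemma~\ref{lem:planar}(3), the remainder at $b\in\Sigma$ is at most $\epsilon(|b|)|b|^{-i}$, where $\epsilon(0+)=0$ and $\epsilon(y)\le C(1+y)^i$. Use Cauchy's formula for the $k$th derivative on the boundary of $\Sigma\cap\{|b|\ge|a|/k\}$. On the arc, $|a-b|\ge|a|(1-\frac1k)$. On the two rays, $|a-b|\ge|a|+|b|\sin\eta$. With $|b|=y|a|/k$, the remainder contributes at most
\[
C\,k!\,k^{i-1}|a|^{-j}\Bigl[\epsilon\bigl(\tfrac{|a|}k\bigr)+\int_1^\infty\epsilon\bigl(\tfrac{y|a|}k\bigr)\,y^{-i}\bigl(1+\tfrac{y\sin\eta}k\bigr)^{-k-1}dy\Bigr].
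\]
The bracket tends to $0$ by dominated convergence, which proves~\eqref{eq:high}.

\emph{The central arc.} By Lemma~\ref{lem:planar}(2) and compactness, the ratios $\alpha/\alpha_*$, $a/a_*$ and $H/H_*$ are $1+O(|\varphi|/\delta)$ for complex $|\varphi|\le c\delta$, uniformly in $\xi_*$. Let $\Lambda(\varphi)=-j\log(a/a_*)-\mathrm im\varphi$. Then $\Lambda'=\mathrm i(j\alpha/a-v)$, so $\Lambda'(0)=0$ and $\Lambda''(0)=-\sigma^2$. Cauchy's inequality gives $|\Lambda'''|\le Cv/\delta^2\le C\sigma^2/\delta$ for $|\varphi|\le c\delta/2$.

Fix $\eta'$ so small that $|\arg a|\le\eta$ and $\Re\Lambda\le-\sigma^2\varphi^2/4$ on the arc $|\varphi|\le\eta'\delta$. Since $\sigma\delta\to\infty$, \eqref{eq:high} and dominated convergence in the variable $\sigma\varphi$ show that this arc contributes $(\kappa+o(1))\Omega$.

\emph{The rest of the circle.} Let $\Phi_t(x)=\sum_lt^lD^lx/l!$ be the flow of $D$, so that $a(\Phi_t(x))=a(x)-t$. If $f(\Phi_t(x))$ is holomorphic and bounded by $S$ for $|t|\le\rho$, then
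\begin{equation}\label{eq:cauchy}
|D^kf(x)|\le k!\,S\rho^{-k}.
\end{equation}
We show that $\eta'\delta\le|\varphi|\le\pi$ contributes $o(\Omega)$. Passing to subsequences, we may assume that $\xi_*$ converges.

\begin{itemize}
\item \emph{Case $\xi_*\to0$.} Follow the flow along a ray $t=ye^{\mathrm i\psi}$, as long as $|\Phi_t|\le x_c/2$. The point $u=1/\Phi_t$ satisfies $du/dy=-12e^{\mathrm i\psi}\omega$ with $\Re\omega>0$. So $\Re(e^{-\mathrm i\psi}u)$ decreases, and $\arg u$ varies by at most $2\pi$. If $|\Phi_t|$ reaches $x_c/2$, it follows that $|a(\Phi_t)|\le C$, and so
\[
|t|\ge|a(x)|-C\ge\Re\bigl(e^{\mathrm i\varphi}a(x)\bigr)-C\ge a_*+(1-\cos\varphi)\,\alpha_*-C .
\]
Thus~\eqref{eq:cauchy} holds with $S=O(1)$ and $\rho=a_*+c\alpha_*=a_*(1+cv/j)$. Here $|H|\le CH_*$, $v=o(j)$ and $\rho=o(j)$. The contribution divided by $\Omega$ is at most $C\sigma\rho^i(1+cv/j)^{-j}\le j^Ce^{-cv}$, which tends to $0$.

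\item \emph{Case $\xi_*\to\xi_\infty\in\,]0,x_c[$.} The double series $\Phi_t(x)$ has nonnegative coefficients. By Pringsheim's theorem, $\Phi_t(\xi_\infty)$ converges up to $t=a(\xi_\infty)$, where it equals $x_c$. The series contains the terms $12tx^2$ and $72tx^3$. So $|\Phi_t(x)|<x_c$ if $|x|=\xi_\infty$, $x\ne\xi_\infty$ and $|t|\le a(\xi_\infty)$. By compactness, \eqref{eq:cauchy} holds with $S=O(1)$ and $\rho=(1+c)a_*$. The relative contribution is exponentially small in $j$.

\item \emph{Case $\xi_*\to x_c$.} Let $Y=|1-X|/\delta$, so that $Y^2\ge1+c\varphi^2/\delta^2$. Near $x_c$, $f$ is a meromorphic function of $a^{1/5}$. So~\eqref{eq:cauchy} holds with $\rho=|a|(1-\frac1j)$ and $S=C(j/|a|)^i$. Recall that $a\sim c(1-X)^{5/4}$, while $Y\ge1+c$ on our range. In a small fixed neighbourhood of $x_c$ we therefore have $|a|\ge Ya_*$ and $|H|\le CYH_*$. The relative contribution of this neighbourhood is at most
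\[
C\sigma j\int_{\eta'\delta}^{\pi}Y^{1-j}d\varphi\le C\sigma\delta\,je^{-cj}\to0 .
\]
Outside it we take $\rho=c$ and $S=O(1)$, and obtain at most $C\sqrt j\,\delta^{-5/4}(C\delta^{5/4})^j\to0$.\qedhere
\end{itemize}
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:bulk}.}
Proposition~\ref{prop:transfer} with $e=M_1$ gives, in the range of the theorem,
\begin{equation}\label{eq:MOmega}
[x^m]M_j\le[x^m]\,UM_j=O(\Omega(j,m)).
\end{equation}
Each $e_i$ is regular and satisfies $e_i\preceq Ci^{-2}M_i$. So it meets the hypothesis of Proposition~\ref{prop:transfer} with some constant $\kappa_i$. Moreover $UT^{j-i}e_i\preceq Ci^{-2}UM_j$. We may therefore divide~\eqref{eq:unroll} by $\Omega$ and pass to the limit term by term. The term $q_j$ in~\eqref{eq:extract} contributes $O((2/3)^j\Omega)$. The theorem follows, with
\begin{equation}\label{eq:K}
K=-\frac12\sum_{i\ge2}\kappa_i ,
\end{equation}
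the series being absolutely convergent. \hfill$\square$

\section{The window of maximal genus}
\label{sec:window}

Let $\Gamma^*(y)=\Gamma(y)/(\sqrt{2\pi}\,y^{y-1/2}e^{-y})$, which tends to $1$ as $y\to\infty$.

\begin{theorem}[Uniform asymptotics]
\label{thm:uniform}
We have $K=\frac1{2\sqrt2\,\pi}$. As $h\to\infty$, uniformly in $v\ge1$,
\[
\sP(n,v)\sim\frac{\Omega(h-1,\,n+1)}{2\sqrt2\,\pi\;\Gamma^*(v)\;\Gamma^*\bigl(\frac v{2\alpha_*}\bigr)} .
\]
\end{theorem}

The two factors $\Gamma^*$ matter only when $v=O(\log n)$. In this window we keep $N$ bounded and use~\eqref{eq:riccati} as a recurrence in $n$.

\begin{lemma}
\label{lem:fixedN}
There is an entire function $\Psi$ such that, locally uniformly in $N\in\mathbb C$,
\[
P_n(N)=12^n\,n!\,n^{(N-1)/2}\bigl(\Psi(N)+O(1/n)\bigr).
\]
It satisfies $\Psi(0)=0$, $\Psi(1)=6/\pi$ and $N\,\Psi(N+2)=12\,\Psi(N)$.
\end{lemma}

\begin{proof}
Let $\mathbf M$ be a real symmetric $N\times N$ matrix with density proportional to $e^{-\tr\mathbf M^2/4}$. The Wick expansion~\cite{MW} is
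\begin{equation}\label{eq:goe}
\log\mathbb E\,e^{t\tr\mathbf M^3/6}=\sum_{n\ge1}\bigl(P_n(N)+\tau_n(N)\bigr)\frac{t^{2n}}{12n}.
\end{equation}
A series with nonnegative coefficients is dominated by its exponential, and $(\tr\mathbf M^3)^2\le(\tr\mathbf M^2)^3$. The moments of the $\chi^2$ law then give $P_n(N)=O(12^nn!\,n^C)$. In the same way~\eqref{eq:wick} gives $\tau_n(N)=O(6^nn!\,n^C)$, and this bound also holds for the coefficients $R_n$, $B_n$. As $P_n$ and $\tau_n$ have nonnegative coefficients, the bounds are locally uniform in $N\in\mathbb C$.

Since $P_0=N$ and $B_0=2N-1$, equation~\eqref{eq:riccati} reads, for $n\ge2$,
\[
P_n=\bigl(12n+6(N-1)\bigr)P_{n-1}+R_n+2NB_{n-1}+\sum_{i=1}^{n-2}(P_i+2B_i)P_{n-1-i}.
\]
Let $s_n=12^nn!\,n^{(N-1)/2}$ and $g_n=P_n/s_n$. The term $R_n$, and the terms containing $B_i$ with $i>n/2$, are exponentially smaller than $s_n$. In each remaining product, apply the bounds above to a factor of index at most $n/2$, leaving a factor $P_k=s_kg_k$ with $k\ge n/2-1$. Since $\sum_{1\le i\le n/2}i^C\,i!\,(n-1-i)!/n!=O(n^{-2})$, we get
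\[
|g_n-g_{n-1}|\le Cn^{-2}\bigl(1+\max_{k<n}|g_k|\bigr).
\]
Hence $g_n$ is bounded and converges at rate $1/n$. Its limit $\Psi$ vanishes at $0$, as every $P_n$ does.

For $N=1$, comparing~\eqref{eq:goe} with $\log Z_1$ gives $P_n(1)+\tau_n(1)=2^{n+1}\tau_n(1)$. Now $\tau_n(1)$ is the number of closed linear $\lambda$-terms of size $3n+2$, which is asymptotic to $\frac3\pi6^nn!$~\cite{BGJ}. So $\Psi(1)=6/\pi$.

Finally, take the coefficient of $z^n$ in~\eqref{eq:shift}. By the same estimates on products, it reads $(N+1)P_n(N)-N(N+1)P_{n-1}(N+2)=O(|s_n|/n)$. Dividing by $s_n$ gives the functional equation.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:uniform}.}
Define $E$ on $[0,\infty[$ by
\[
\frac{\Psi(N)}N=E(N)\,\frac{6^{(N+1)/2}}{2\sqrt\pi\,\Gamma(N/2+1)} .
\]
By Lemma~\ref{lem:fixedN}, $E$ is continuous and $2$-periodic, and $E(1)=1$.

Suppose that $j\to\infty$ and $v=O(\log j)$, and let $\ell=\frac12\log n$. We extract the coefficient of $N^{v-1}$ in $e^{\ell N}g_n(N)/N$ by Selberg's method~\cite{Sel}. For $v\ge2$, integrate on the circle $|N|=N_0:=(v-1)/\ell$. There $g_n(N)/N$ differs from its value at $N_0$ by $O(N_0|\arg N|)$. This difference contributes $O(N_0/\sqrt v)=O(\ell^{-1/2})$ times $\ell^{v-1}/(v-1)!$. Hence
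\begin{equation}\label{eq:selberg}
\sP(n,v)=\frac{12^nn!}{\sqrt n}\,\frac{\ell^{v-1}}{\Gamma(v)}\Bigl(\frac{\Psi(N_0)}{N_0}+o(1)\Bigr).
\end{equation}
For $v=1$ this is immediate, with $\Psi'(0)$ in the bracket.

Put $y=v/(2\alpha_*)=j/(2a_*)$. From~\eqref{eq:param}, $2\alpha_*=\log(6j/y)+O(v/j)\sim\log j$. So $c/\log j\le y\le C$ and $N_0=2y+o(1)$. Moreover
\[
\ell^{v-1}\sim\alpha_*^{v-1}(y/6)^y=\Bigl(\frac v{2y}\Bigr)^{v-1}(y/6)^y,\qquad
\frac{12^nn!}{\sqrt n}\sim12^{j+v-1}\,\Gamma(j)\,j^{v-1/2}.
\]
On the other hand, Lemma~\ref{lem:planar}(2) gives $12\xi_*a_*=\Delta_*/(1+v/j)$ with $\Delta_*=1-6\xi_*+O(\xi_*^2)$. So $\xi_*=\frac y{6j}(1+O(v/j))$ and $(12\xi_*a_*)^{-j}\sim e^{v+y}$. Also $H_*\sim\xi_*^{1/2}$ and $\sigma^2\sim v$. Therefore
\[
\Omega(j,m)\sim\frac{12^j\,\Gamma(j)\,e^{v+y}}{\sqrt{2\pi v}}\Bigl(\frac{6j}y\Bigr)^{v-1/2}.
\]
Dividing~\eqref{eq:selberg} by this expression gives
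\begin{equation}\label{eq:match}
\frac{\sP(n,v)}{\Omega(j,m)}=\frac{E(2y)+o(1)}{2\sqrt2\,\pi\,\Gamma^*(v)\,\Gamma^*(y)} .
\end{equation}

Fix $N>0$. For each integer $k\ge0$, the choice $v=\lfloor(N/2+k)\log j\rfloor$ makes $2y\to N+2k$. By periodicity, the ratio~\eqref{eq:match} then tends to $E(N)/(2\sqrt2\,\pi\,\Gamma^*(N/2+k))$. Let $k\to\infty$ sufficiently slowly with $j$. Theorem~\ref{thm:bulk} applies to the resulting sequence and gives $K=E(N)/(2\sqrt2\,\pi)$. So $E$ is constant, equal to $E(1)=1$.

Every sequence with $j\to\infty$ has a subsequence along which $v/\log j$ is bounded or tends to infinity. In the first case the theorem is~\eqref{eq:match}. In the second it is Theorem~\ref{thm:bulk}, since $v$ and $v/\alpha_*$ tend to infinity. \hfill$\square$

\section{The Stokes constant}
\label{sec:stokes}

Garoufalidis and Mari\~no~\cite{GM} define $\mathsf u_0=1$, $\mathsf v_0=-\sqrt3$ and
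\[
\mathsf u_g=\frac{25(g-1)^2-1}{48}\mathsf u_{g-1}-\frac12\sum_{k=1}^{g-1}\mathsf u_k\mathsf u_{g-k},\qquad
2\sqrt3\,\mathsf v_j=-3\mathsf u_{j/2}+\frac{5j-6}2\mathsf v_{j-1}+\sum_{k=1}^{j-1}\mathsf v_k\mathsf v_{j-k},
\]
with $\mathsf u_{j/2}=0$ for odd $j$. With $A=8\sqrt3/5$, their Stokes constant $S'$ is defined by $\mathsf v_j\sim\frac{S'}{2\pi\mathrm i}(A/2)^{-j}\Gamma(j)$.

\begin{theorem}
\label{thm:stokes}
We have $S'=\mathrm i\sqrt6$, that is, $\displaystyle\mathsf v_j\sim\frac{\sqrt6}{2\pi}\Bigl(\frac5{4\sqrt3}\Bigr)^j\Gamma(j)$.
\end{theorem}

By Carrell's theorem~\cite{Car}, $p_{(j+1)/2}=2^{(3-j)/2}\,\mathsf v_j/\Gamma(\frac{5j-1}4)$, so this is also an equivalent for the Bender--Canfield constants.

\begin{proof}
Let $u=1-12r$. By regularity and Proposition~\ref{prop:defect}, there are constants $\hat u_j,\hat w_j$, with $\hat u_0=\hat w_0=1$, such that as $x\to x_c$
\[
u_j=(\hat u_j+o(1))\,\Delta^2a^{-j},\qquad w_j=(\hat w_j+o(1))\,\Delta a^{-j},\qquad q_j=O(\Delta^2a^{-j})\quad(j\ge1).
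\]
These are leading terms of Laurent series, so they may be differentiated. Since $6x\theta=\frac12\Delta D$, each operator $N\sG_k$ sends $\Delta^la^{-j}$ to $\frac12(j-\frac l5)\Delta^{l+1}a^{-j-1}$ at leading order.

The right side of~\eqref{eq:p34} is $(1-3u^2+2u^3)/432$. At index $j\ge2$, the terms $u^3$, $u'^2$ and $uu''$ are $O(\Delta^6a^{-j})$. The terms of order $\Delta^4a^{-j}$ thus come from $u^2=2u''$. In~\eqref{eq:w}, the term $Gq_{j-1}$ is $O(\Delta^3a^{-j})$ and does not contribute at order $\Delta^2a^{-j}$. We obtain
\[
\sum_{i=0}^j\hat u_i\hat u_{j-i}=\tfrac12(j-\tfrac{12}5)(j-\tfrac85)\,\hat u_{j-2},\qquad
\sum_{i=0}^j\hat w_i\hat w_{j-i}-2(j-\tfrac65)\,\hat w_{j-1}=\hat u_j .
\]
These are the recurrences of~\cite{GM}, with $\hat u_j=(A/2)^j\mathsf u_{j/2}$ and $\hat w_j=-(A/2)^j\mathsf v_j/\sqrt3$.

At $x_c$ we have $UT^{j-i}e_i=(\kappa_i\Gamma(j)+o(1))\Delta a^{-j}$. So~\eqref{eq:unroll}, \eqref{eq:K} and Theorem~\ref{thm:uniform} give
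\[
\frac{\hat w_j}{\Gamma(j)}=\sum_{i=2}^j\kappa_i\longrightarrow-2K=-\frac1{\sqrt2\,\pi}.\qedhere
\]
\end{proof}

\section{Local limit}
\label{sec:local}

A \emph{triangulation of the $p$-gon} is a map on any closed connected surface, rooted in a face bounded by a simple cycle of length $p$, whose other faces are triangles. For $p=2$ we also allow the single edge. Opening the root edge into a digon and drawing a loop inside it identifies rooted triangulations with triangulations of the $1$-gon having at least three triangles. We use this identification throughout.

Let $\mathfrak t$ be a finite planar triangulation of the $1$-gon with $d$ vertices and one hole, which is simple and has length $p$. We write $\mathfrak t\subset\mathfrak m$ if $\mathfrak m$ is obtained by filling the hole with a triangulation of the $p$-gon. For $0<\lambda\le x_c$, the \emph{planar stochastic hyperbolic triangulation} $\mathbb T_\lambda$ is a random infinite, locally finite, one-ended planar triangulation such that $\mathbb P(\mathfrak t\subset\mathbb T_\lambda)=C_p\lambda^d$ for some constants $C_p$~\cite{Cur,Bud}.

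\begin{theorem}
\label{thm:local}
Let $h/n\to\vartheta\in\,]0,1[$, and let $\lambda=\xi(\alpha)$, where $\alpha/a(\alpha)=(1-\vartheta)/\vartheta$. A uniform rooted non-orientable triangulation with $2n$ faces and Euler genus $h$ converges in law to $\mathbb T_\lambda$ for the local topology.
\end{theorem}

\begin{proof}
We use the peeling equations, as in~\cite{AS,BL}. Write $\Omega=\Omega(j,m)$, and let $\sT(v,h)=\sP(n,v)+\tau(n,v)$ and $\mathcal T_h=\sum_v\sT(v,h)x^{v+h-1}$.

\emph{Estimates.} The quantity $a_*^{-j}\xi_*^{-m}$ is the minimum of $a^{-j}x^{-m}$ on $]0,x_c[$. Hence, for fixed integers $d$ and $k$,
\[
\Omega(j,m-d)\sim\lambda^d\,\Omega,\qquad\Omega(j-k,m-d)=O(n^{-k}\Omega).
\]
By~\eqref{eq:MOmega} and the definition of $T$, we also have $[x^{m-d}]\omega M_{j-k}=O(n^{-k}\Omega)$. Since $(6n+4)\tau(n,v)=[x^{n+2}]r_h$, Proposition~\ref{prop:defect} gives $\tau(n,v)\le C(2/3)^h[x^{n+1}]\omega M_{h-1}$ for all $h\ge2$. So orientable triangulations form a vanishing proportion, and we may include them. Then $\sT(v-d,h)\sim\lambda^d\,\sT(v,h)$.

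Proposition~\ref{prop:defect} also gives $\mathcal T_h\preceq C\omega M_{h-1}$ for $h\ge2$. The series $\mathcal T_0$ and $\mathcal T_1$ converge at $x_c$, as $r_0$, $q_0$ and $\Delta$ converge absolutely there. By Lemma~\ref{lem:rare},
\begin{equation}\label{eq:split}
\sum_{h_1=1}^{h-1}\mathcal T_{h_1}\mathcal T_{h-h_1}\preceq C\,\omega M_{j-1}.
\end{equation}

\emph{Peeling.} Let $\sT_p(k,h)$ count the triangulations of the $p$-gon with $k$ inner vertices and Euler genus $h$. Then $\sT_1(v-1,h)=\sT(v,h)$. Coning off the boundary shows that $\sT_p(k,h)\le\sT(k+p+1,h)$. Remove the triangle along the root edge. Its third corner lies either at an inner vertex or on the boundary, so
\[
\sT_p(k,h)=\sT_{p+1}(k-1,h)+\sum_{i=1}^p\ \sum_{\substack{k_1+k_2=k\\h_1+h_2=h}}\sT_i(k_1,h_1)\,\sT_{p+1-i}(k_2,h_2)+\mathsf E_p .
\]
Here $\mathsf E_p$ counts the cases where the third corner is on the boundary and the rest stays connected. The rest then has one boundary and Euler genus $h-1$, or two boundaries and Euler genus $h-2$. Coning off, and marking the second cone if there is one, gives
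\[
\mathsf E_p=O\bigl(\sT(k+p+2,h-1)+n\,\sT(k+p+3,h-2)\bigr).
\]

Take $k=v-d$ with $p$ and $d$ fixed. Then $\mathsf E_p=O(\Omega/n)$. By~\eqref{eq:split}, the terms with $h_1,h_2\ge1$ also sum to $O(\Omega/n)$. The coefficients of $\omega M_j$ in $X$ are nondecreasing, so a term with $h_1=0$ is at most $C\,\sT_i(k_1,0)\,x_c^{k_1}\,\Omega$, which is summable in $k_1$. The case $h_2=0$ is symmetric. Put $W_i=\sum_k\sT_i(k,0)\lambda^k$. Dominated convergence and induction on $p$ now give $\sT_p(v-d,h)/\sT(v,h)\to c_p\lambda^d$ for all $d$, where
\[
c_1=1/\lambda,\qquad c_p=\lambda c_{p+1}+2\sum_{i=1}^pW_i\,c_{p+1-i}.
\]
One peeling step in $\mathbb T_\lambda$ gives the same recurrence for $C_p$, and the bare loop gives $C_1=1/\lambda$. So $c_p=C_p$, and the probability of containing any given $\mathfrak t$ converges to $\mathbb P(\mathfrak t\subset\mathbb T_\lambda)$.

\emph{Balls.} Fix a radius. Peel $\mathbb T_\lambda$ by layers, filling in the finite components, until the ball of that radius is discovered. This stops almost surely, so the possible outcomes $\mathfrak t$ satisfy $\sum_{\mathfrak t}\mathbb P(\mathfrak t\subset\mathbb T_\lambda)=1$. A triangulation with $h\ge1$ contains at most one of these outcomes, namely the result of the same exploration with the planar components filled in. That outcome determines its ball. Fatou's lemma then gives the convergence in law of the ball.
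\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Up to summable defects, the numbers of non-orientable triangulations obey a linear recurrence that removes one cross-cap at a time. The total defect is a single constant. For $h$ small compared with $n$ it appears as the Stokes constant $\mathrm i\sqrt6$, and near the maximal genus it appears as the constant $3/\pi$ in the count of closed linear $\lambda$-terms. Uniformity in $v$ is what allows the first to be computed from the second.

We have not proved a rate of convergence in Theorem~\ref{thm:uniform}, nor determined the second Stokes constant of~\cite{GM}, which governs the higher instanton series. It would be useful to have a bijective proof of~\eqref{eq:riccati}, and an analogue for general maps counted by edges. For larger face degrees the band of the Pfaffian widens, and the Riccati equation should be replaced by a system. Distances in non-orientable triangulations of high genus also remain to be studied.

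\end{document}
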